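\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\C{\mathbb{C}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\eps{\varepsilon}
\newcommand\cost{\operatorname{cost}}
\newcommand\comp{\operatorname{comp}}
\newcommand\Span{\operatorname{span}}

\begin{document}
\title[Subspaces of logarithmic dimension]{Dense subsets of $\F_p^n$ contain affine subspaces of logarithmic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we show that a subset of $\F_p^n$ of positive density contains an affine subspace of dimension $c_p\log n$ once $n$ is large. This is best possible apart from the value of $c_p$, and was previously known for $p=2$ and $p=3$. It follows from a quasipolynomial Szemer\'edi theorem for subspaces in which the exponent does not depend on the dimension of the subspace.
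\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we determine, up to a constant factor, the dimension of the subspaces guaranteed by the finite field form of Szemer\'edi's theorem. Furstenberg and Katznelson \cite{fk} proved that dense subsets of $\F_p^n$ contain affine subspaces whose dimension tends to infinity with $n$. In the other direction, the union bound shows that a random set of density $1/2$ contains none of dimension greater than $\log_p n+\log_p\log n+O_p(1)$. We show that no dense set does substantially better than a random one at avoiding subspaces.

For $p=2$ this is Szemer\'edi's cube lemma \cite{szemeredi-4}; see also \cite{bonin-qin}. For $p=3$ it was proved by Fox and Pham \cite{fox-pham}. Their argument iterates the fact that a set of density $\alpha$ in $\F_3^n$ contains a proportion $\alpha^{O(1)}$ of all lines, which rests on the solution of the cap set problem \cite{clp,eg}. No such polynomial bound is known for any $p\geq5$. The papers \cite{fy,gijswijt} discuss the problem further.

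The standard route to bounds for longer patterns is the density-increment method of Roth and Gowers \cite{gowers-longaps}. Green and Tao \cite{green-tao-yet} showed how to run it with the inverse theorem for the Gowers norms as a black box, and Leng, Sah and Sawhney \cite{lss} made this efficient. In the integers, quasipolynomial bounds were obtained by Kelley and Meka \cite{km} for three-term progressions, and recently by OpenAI \cite{openai} for all lengths. However, a quasipolynomial bound for lines does not answer our question. Each application of it raises $\log(1/\alpha)$ to a fixed power, so iteration reaches only dimension $c\log\log n$. What is needed is an exponent independent of the dimension.

\begin{theorem}\label{main}
For every prime $p$ there is a constant $C=C_p$ with the following property. Let $m\geq1$, and let $A\subseteq\F_p^n$ have density $\alpha>0$. Then the proportion of tuples $(x,h_1,\dots,h_m)$ with $x+\Span(h_1,\dots,h_m)\subseteq A$ is at least
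\[ \exp\big(-(p^m\log(2/\alpha))^{C}\big). \]
Moreover, if $n\geq(p^m\log(2/\alpha))^{C}$ then $A$ contains an affine subspace of dimension $m$.
\end{theorem}

\emph{Remark.} Thus dimension $c_p\log n$ is attained for all densities down to $\exp(-n^{c_p})$. Also, every $r$-colouring of $\F_p^n$ has a monochromatic $m$-dimensional affine subspace once $n\geq(p^m\log 2r)^C$. For fixed $r\geq2$ the affine Ramsey number is therefore $p^{\Theta(m)}$, the lower bound coming from a random colouring. The case $m=1$ is the finite field analogue of the main theorem of \cite{openai}.

The idea is that the missing polynomial bound does hold \emph{relative to a variety}. Every set has some density $\delta$ on a variety $W$ of small codimension in which it contains a proportion $\gg\delta^p$ of the lines. We prove this in a form (Proposition \ref{structure}) in which density and codimension are measured by a single quantity, and this quantity grows only by a factor of about $p$ each time a dimension is added to the subspace.

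The outline of the proof of that proposition is taken from \cite{openai}. One compares a function with products of its shifts, samples flat objects inside a structured set one degree at a time, and lifts local density increments without increasing the number of equations. We use no result of that paper, and in $\F_p^n$ both the comparison and the lifting follow from one short argument (\S\ref{sec-global}). Lines are counted by means of an inequality modelled on Tsirelson's bound for quantum correlations \cite{tsirelson}; this turns upper bounds into lower bounds for patterns of any length (\S\ref{sec-count}). For three terms that role is played by the positivity argument of \cite{km}, which was extended to graphs in \cite{fhhk}. The sampling is done in \S\ref{sec-sample}, and Theorem \ref{main} is deduced in \S\ref{sec-main}.

\section{Notation and results from the literature}\label{sec-prelim}

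Since the case $p=2$ is classical we fix an odd prime $p$, and put $s:=p-2$. All constants may depend on $p$. The letters $U,V,X$ denote finite vector spaces over $\F_p$, norms and convolutions are normalised by averaging, and $e(a):=e^{2\pi ia/p}$. Parameters called $M$, with or without decorations, are at least $2$. We write
\[ \Lambda(f):=\E_{x,h}\prod_{i\in\F_p}f(x+ih),\qquad \|f\|_{(t)}:=\max_{\deg P\leq t}|\E\, f\,e(P)|, \]
so that $\|f\|_{(t)}$ is at most the Gowers norm $\|f\|_{U^{t+1}}$. The \emph{weight} of a combination $\sum_ic_ie(P_i)$ is $\sum_i|c_i|$.

A \emph{variety of type} $\mathbf d=(d_1,\dots,d_s)$ is a nonempty set $\bigcap_j\Phi_j^{-1}(0)$, where $\Phi_j:V\to\F_p^{d_j}$ is a polynomial map of degree at most $j$. We call $|\mathbf d|:=\sum_jd_j$ its \emph{codimension}, and say that it has \emph{degree at most $t$} if $d_j=0$ for $j>t$. The only variety of degree $0$ is $V$. By Warning's theorem \cite{warning},
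\begin{equation}\label{warning}
\text{a variety of type $\mathbf d$ has density at least $p^{-s|\mathbf d|}$.}
\end{equation}

If $\deg P\leq t$ then $T_P(h_1,\dots,h_t):=\Delta_{h_1}\cdots\Delta_{h_t}P$ is a symmetric multilinear form, and $\|e(P)\|_{U^t}^{2^t}=\E\,e(T_P)$. We use Weyl differencing in the following form. If $H_1,\dots,H_t$ are subspaces, $G$ is $1$-bounded and $H_1$-invariant, and $P$ is any $\F_p$-valued function, then
\begin{equation}\label{weyl}
|\E\,G\,e(P)|^{2^t}\leq\E_x\E_{h_i\in H_i}\,e(\Delta_{h_1}\cdots\Delta_{h_t}P(x)).
\end{equation}

We quote three substantial theorems. The first is the main result of a recent preprint of Mili\'cevi\'c \cite{milicevic-inverse}.

\begin{theorem}[Inverse theorem]\label{inverse}
If $0\leq t\leq s$, and $f:V\to\C$ is $1$-bounded with $\|f\|_{U^{t+1}}\geq e^{-M}$, then $\|f\|_{(t)}\geq\exp(-M^{O(1)})$.
\end{theorem}

The second is the polynomial bound for partition rank in terms of analytic rank, due to Janzer \cite{janzer} and Mili\'cevi\'c \cite{milicevic-rank}. It is applied to $T_P$, noting that $P(x)-T_P(x,\dots,x)/t!$ has degree less than $t$.

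\begin{theorem}[Bias implies low rank]\label{rank}
Suppose that $1\leq t\leq s$, $\deg P\leq t$ and $\|e(P)\|_{U^t}\geq e^{-M}$. Then $P=R_0+\sum_{i=1}^rR_iR_i'$, where $r\leq M^{O(1)}$, all the $R_i,R_i'$ have degree less than $t$, and $\deg R_i+\deg R'_i\leq t$ for $i\geq1$. In particular, by Fourier expansion, $e(P)$ is a combination of weight $\exp(M^{O(1)})$ of phases of degree less than $t$.
\end{theorem}

The third is the theorem of Kelley and Meka \cite{km} on near-uniformity of convolutions; see also \cite{bloom-sisask}. Call a subset of an affine space $Z$ \emph{$(\eps,r)$-regular} if its density on each affine subspace of $Z$ of codimension at most $r$ is at most $1+\eps$ times its density on $Z$. Write $\mu_B:=1_B/\E1_B$.

\begin{theorem}[Kelley--Meka]\label{km}
There is a constant $C\geq1$ such that, if $B,B'\subseteq V$ are $(M^{-C},M^C)$-regular and have density at least $e^{-M}$, then $\|\mu_B*\mu_{B'}-1\|_{L^M}\leq1/M$.
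\end{theorem}

The inverse theorem will be used through the following standard duality argument (compare \cite{gowers-hb}).

\begin{lemma}[Approximation by phases]\label{duality}
Let $0\leq t\leq s$, and let $N$ be a seminorm on functions $V\to\C$ with $N(g)\leq e^M\|g\|_1$. Suppose that every $1$-bounded $g$ with $N(g)\geq e^{-3M}$ has $\|g\|_{U^{t+1}}\geq e^{-M'}$. Then every $1$-bounded $f$ is within $e^{-M}$, in the seminorm $N$, of a combination of weight $K=\exp(M'^{O(1)})$ of phases of degree at most $t$.
\end{lemma}

\begin{proof}
Otherwise the separating hyperplane theorem gives $\psi$ with $|\langle f,\psi\rangle|>1$, with $\|\psi\|_{(t)}\leq1/K$, and with $|\langle g,\psi\rangle|\leq e^MN(g)$ for all $g$. Hence $\|\psi\|_\infty\leq e^{2M}$ and $1<\|\psi\|_2^2\leq e^MN(\psi)$. The hypothesis applies to $e^{-2M}\psi$, and for suitable $K$ this contradicts Theorem \ref{inverse}.
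\end{proof}

\section{From local varieties to global ones}\label{sec-global}

Let $\phi:U\to X$ be a random affine map. For $G:X\to\C$ put
\[ N_t(G):=\E_\phi\|G\circ\phi\|_{(t)}. \]
Suppose that $F\circ\phi$ often has positive mean on a variety depending on $\phi$. We show that this variety can be replaced by the pullback of a fixed set, with the same number of equations of each degree.

Let $1\leq\tau\leq s$. Let $\cQ_1\subseteq\dots\subseteq\cQ_\tau$ be vector spaces of functions $X\to\F_p$ such that $Q\circ\phi$ always has degree at most $t$ when $Q\in\cQ_t$. A \emph{system of type $\mathbf d$} is a tuple $\Theta$ of $|\mathbf d|$ polynomials in variables that have been assigned degrees in $\{1,\dots,\tau\}$, consisting for each $j$ of $d_j$ polynomials of total assigned degree at most $j$. A \emph{$\cQ$-set of type $\mathbf d$ and size $r$} is a set
\[ \{x\in X:\Theta(Q_1(x),\dots,Q_r(x))=0\}, \]
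where $\Theta$ is such a system and $Q_i\in\cQ_t$ if the $i$th variable has degree $t$.

\begin{proposition}\label{global}
For each $C_0$ there is $C_1$ with the following property. Let $F:X\to[-1,1]$ and $M_1:=M_0^{C_1}$, and let $\mathbf d$ be a type with $|\mathbf d|\leq M_0$ and $d_j=0$ for $j>\tau$. Suppose that:
\begin{enumerate}
\item[(a)] whenever $M_0\leq M\leq M_1$, $1\leq t\leq\tau$ and $Q\in\cQ_\tau$, the function $Fe(Q)$ is within $e^{-M}$, in the seminorm $N_t$, of a combination of weight at most $\exp(M^{C_0})$ of functions $e(Q')$ with $Q'\in\cQ_t$;
\item[(b)] with probability at least $e^{-M_0}$ there is a variety $Y_\phi\subseteq U$ of type $\mathbf d$ with $\E_U(F\circ\phi)1_{Y_\phi}\geq e^{-M_0}$.
\end{enumerate}
Then there is a $\cQ$-set $Y$ of type $\mathbf d$ and size at most $M_1$ such that $\E_U(F1_Y)\circ\phi\geq e^{-M_1}$ with probability at least $e^{-M_1}$.
\end{proposition}

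\begin{proof}
Implied constants here may depend on $C_0$. We prove the following statement for $t=\tau,\tau-1,\dots,0$, with some $M$ satisfying $M_0\leq M\leq M_0^{O(1)}$.

\smallskip
$(S_t)$ There is a system $\Theta$ of type $\mathbf d$ in at most $M$ variables, divided into \emph{global} variables and \emph{local} variables, the local ones having degree at most $t$. There is a tuple $\mathbf Q$ of functions, one from the appropriate space $\cQ_j$ for each global variable. With probability at least $e^{-M}$ there is a tuple $\mathbf P$ of polynomials on $U$, one of at most the assigned degree for each local variable, such that
\begin{equation}\label{score}
\E_{u\in U}F(\phi(u))\,1\{\Theta(\mathbf Q(\phi(u)),\mathbf P(u))=0\}\geq e^{-M}.
\end{equation}
Only $\mathbf P$ may depend on $\phi$.
\smallskip

Hypothesis (b) gives $(S_\tau)$, and $(S_0)$ is the desired conclusion. Assume $(S_t)$ with $t\geq1$. Write $\mathbf P=(P,P')$, where $P=(P_1,\dots,P_k)$ corresponds to the local variables of degree exactly $t$. The Fourier expansion of $1\{\Theta=0\}$ expresses the left side of \eqref{score} as a sum of at most $p^M$ terms
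\begin{equation}\label{terms}
\E_U(G_\xi\circ\phi)\,e(\lambda\cdot P+\zeta\cdot P'),\qquad G_\xi:=F\,e(\xi\cdot\mathbf Q),
\end{equation}
with $1$-bounded coefficients. Put $\eta:=\frac12e^{-M}p^{-M}$. By (a), each $G_\xi$ is within $\eta^2/2$ in $N_t$ of a combination $G'_\xi$ of functions $e(Q)$, $Q\in\cQ_t$, of weight at most $K=\exp(M^{O(1)})$. By Markov's inequality, with probability at least $\frac12e^{-M}$ we have both \eqref{score} and
\[ \|(G_\xi-G_\xi')\circ\phi\|_{(t)}\leq\eta/2\quad\text{for all }\xi. \]
Consider such a $\phi$.

Call $\lambda$ \emph{relevant} if \eqref{terms} has modulus at least $\eta$ for some $\xi,\zeta$. Make a linear change of the variables $P_i$, and the corresponding change in $\Theta$, so that the first $l$ coordinate vectors are relevant and span all the relevant vectors. Now replace $P_{l+1},\dots,P_k$ by independent uniformly random constants. On average this deletes from the Fourier expansion only terms with irrelevant $\lambda$, so it changes the left side of \eqref{score} by at most $p^M\eta$. We may therefore choose the constants so that this side remains at least $\frac12e^{-M}$.

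It remains to remove $P_1,\dots,P_l$. For each $i\leq l$ there are $\xi,\zeta$ with
\[ |\E_U(G'_\xi\circ\phi)\,e(P_i+\zeta\cdot P')|\geq\eta/2. \]
Choose $Q^{(1)},\dots,Q^{(k)}$ independently of each other and of $\phi$, each as follows: pick $\xi$ uniformly, and then pick one of the phases of $G_\xi'$ with probability proportional to the modulus of its coefficient (or pick $0$ if $G'_\xi=0$). Since $\deg\zeta\cdot P'<t$, with probability at least $(p^{-M}\eta/4K)^M$ we have
\[ \|e(P_i+Q^{(i)}\circ\phi)\|_{U^t}\geq\eta/4K\quad\text{for all }i\leq l. \]
So we may fix the $Q^{(i)}$ in such a way that this holds for a set of $\phi$ of probability $\exp(-M^{O(1)})$. For these $\phi$, Theorem \ref{rank} gives
\[ P_i=-Q^{(i)}\circ\phi+R_{i,0}+\sum_{a\leq M^{O(1)}}R_{i,a}R'_{i,a}. \]
Substitute this into $\Theta$, treating the $Q^{(i)}$ as new global variables of degree $t$, and the nonconstant $R$'s as new local variables of degree less than $t$. None of these operations raises assigned degrees, so we still have a system of type $\mathbf d$. It depends on $\phi$, but it consists of at most $M$ polynomials of bounded degree in $M^{O(1)}$ variables. There are only $\exp(M^{O(1)})$ such systems, and the pigeonhole principle gives $(S_{t-1})$.
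\end{proof}

\section{Spread functions contain many lines}\label{sec-count}

Call $f:V\to[0,\infty)$ \emph{$(t,D)$-spread} if its mean on every variety of degree at most $t$ and codimension at most $D$ is at most $1$. In this section we prove the following.

\begin{proposition}\label{count}
There are constants $\eps_0>0$ and $C$ such that, if $M\geq1/\eps_0$ and $f:V\to[0,e^M]$ is $(s,M^C)$-spread with $\E f\geq1-\eps_0$, then $\Lambda(f)\geq\frac12$.
\end{proposition}

We need four lemmas. The proof of the first follows the decomposition scheme of \cite{afklm}.

\begin{lemma}[Convolutions are mixtures of subspaces]\label{conv}
Let $B,B'\subseteq V$. Then
\[ |1_B*1_{B'}-w|\leq w/M+E \]
pointwise, where $\|E\|_1\leq e^{-M}$ and $w$ is a nonnegative combination of indicators of affine subspaces of codimension $M^{O(1)}$.
\end{lemma}

\begin{proof}
We may assume that $M$ is a large integer, and that $B,B'$ have density at least $e^{-2M}$ (otherwise take $w=0$). Put $M_1:=10M^2$, $\eps:=M_1^{-C}$ and $r:=M_1^C$, with $C$ as in Theorem \ref{km}. A \emph{box} is a product $S\times S'$, where $S\subseteq Z$ and $S'\subseteq Z'$ for specified cosets $Z,Z'$ of a common subspace. It is \emph{good} if $S,S'$ are $(\eps,r)$-regular and have density at least $e^{-M_1}$ in $Z,Z'$. We first partition almost all of $B\times B'$ into good boxes.

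We use the following greedy procedure. Let $\theta\geq e^{-M_1}$. After discarding at most $\theta|Z|$ points, any $S\subseteq Z$ splits into pieces, each of which is $(\eps',r')$-regular and has density at least $\theta$ in an affine subspace of $Z$ of codimension $O(r'M_1/\eps')$. Indeed, while the remainder has density above $\theta$, we pass repeatedly to subspaces on which it is denser by a factor $1+\eps'$, and remove its part in the last one. Let $r_1$ be the codimension bound for $(\eps',r')=(\eps,r)$.

Take a box in which both densities are at least $e^{-a}$, where $a\leq M_1-4M$, and put $\theta:=e^{-a-2M}$. Split $S$ greedily into $(\eps/4,r+r_1)$-regular pieces $S_i\subseteq Z_i$, of densities $\delta_i\geq\theta$. For each $i$, cut $S'$ along the translates of $Z_i$, and split each part greedily into $(\eps,r)$-regular pieces $S'_{ik}\subseteq Z'_{ik}$. Finally, cut $S_i\times S'_{ik}$ into boxes by cutting $S_i$ along the translates of $Z'_{ik}$.

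In the last step the parts of $S_i$ have density at most $(1+\eps/4)\delta_i$, and mean density $\delta_i$. So those of density below $(1-\eps/2)\delta_i$ hold at most a third of $S_i$. The other parts are $(\eps,r)$-regular and give good boxes. Discard the parts of density below $e^{-a-4M}$. Altogether we have discarded a proportion at most $3e^{-2M}$ of the original box. At most a third of it remains in boxes not known to be good, and in these both densities are at least $e^{-a-4M}$.

Start from $B\times B'$ with $a=2M$, and repeat this $2M$ times. We obtain disjoint good boxes of codimension $M^{O(1)}$ covering all but $6e^{-2M}|V|^2$ points of $B\times B'$. For a good box write $1_S*1_{S'}=c\,u\,1_{Z+Z'}$, where $u$ has mean $1$ on $Z+Z'$. Theorem \ref{km} gives
\[ \E_{Z+Z'}|u-1|1_{|u-1|>1/M}\leq M^{M_1}M_1^{-M_1}\leq e^{-2M}. \]
Let $w$ be the sum of the functions $c1_{Z+Z'}$. The lemma follows, with $\|E\|_1\leq7e^{-2M}$.
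\end{proof}

The next lemma is a finite field version of the shift comparison of \cite{openai}.

\begin{lemma}[Shift comparison]\label{shift}
There is a constant $C$ with the following property. Let $0\leq t<s$ and $f,g:V\to[0,1]$. Suppose that $f$ has mean at most $\theta\leq1$ on every variety of degree at most $t+1$ and codimension at most $M^C$. Then for all but a proportion $e^{-M}$ of $h\in V$, every variety $Y$ of degree at most $t$ and codimension at most $M$ satisfies
\[ \E_xf(x)g(x+h)1_Y(x)\leq(1+1/M)\,\theta\,\E_xg(x+h)1_Y(x)+e^{-M}. \]
\end{lemma}

\begin{proof}
Suppose not. Put $f_0:=f-(1+1/M)\theta$ and $F(x,x'):=\frac12f_0(x)g(x')$ on $X=V^2$. Let $\phi(x):=(x,x+h)$, with $h$ uniformly random. If $t\geq1$, we apply Proposition \ref{global} with $\tau=t$ and
\[ \cQ_j:=\{Q(x)+Q'(x'):\ \deg Q,\deg Q'\leq j+1,\ \deg(Q+Q')\leq j\}. \]
Hypothesis (b) holds with $M_0=M+1$.

To check (a), note that the functions to be approximated have the form $a(x)b(x')$, with $a,b$ both $1$-bounded. Put $N(a):=\sup_{|b|\leq1}\E_h\|a\,b(\cdot+h)\|_{(j)}$. Then $N(a)\leq\|a\|_1$. Also $N(a)\leq\|a\|_{U^{j+2}}$, because the Cauchy--Schwarz inequality gives
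\[ \E_h\|a\,b(\cdot+h)\|_{U^{j+1}}^{2^{j+1}}\leq\|a\|_{U^{j+2}}^{2^{j+1}}\|b\|_{U^{j+2}}^{2^{j+1}}. \]
Let the required accuracy be $e^{-M'}$. Apply Lemma \ref{duality} to $a$, and then to $b$ with an accuracy that allows for the weight just obtained. This approximates $a(x)b(x')$ to within $\frac12e^{-M'}$ in $N_j$ by a combination, of weight $K=\exp(M'^{O(1)})$, of terms $e(Q(x)+Q'(x'))$ with $\deg Q,\deg Q'\leq j+1$. The $N_j$-seminorm of such a term is at most $\|e(Q+Q')\|_{U^{j+1}}$. If this is below $e^{-M'}/2K$ we drop the term. Otherwise Theorem \ref{rank} expands it, with weight $\exp(M'^{O(1)})$, into terms $e(R(x)-Q'(x)+Q'(x'))$ with $\deg R\leq j$. These come from $\cQ_j$, so (a) holds.

The resulting $\cQ$-set is a disjoint union of $\exp(M^{O(1)})$ products $Z\times Z'$ of varieties of degree at most $t+1$ and codimension $M^{O(1)}$. By the pigeonhole principle, one of these products satisfies
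\[ \E_x(f_01_Z)(x)(g1_{Z'})(x+h)\geq\exp(-M^{O(1)}) \]
for all $h$ in a set $H$ of density $\exp(-M^{O(1)})$. When $t=0$ this holds from the outset, with $Z=Z'=V$. Average over $H$, and replace $g1_{Z'}$ by a suitable superlevel set $B$. We get
\[ \E\,f_01_Z\,(1_B*1_{-H})\geq e^{-M_2},\qquad M_2=M^{O(1)}. \]
Apply Lemma \ref{conv} to $B$ and $-H$ with parameter $M_3:=3M+M_2$. If $C$ is large, the hypothesis on $f$ gives $\E f1_Zw\leq\theta\,\E1_Zw$. Hence the left side above is at most
\[ \Big(1+\frac1{M_3}-\Big(1+\frac1M\Big)\Big(1-\frac1{M_3}\Big)\Big)\theta\,\E1_Zw+3e^{-M_3}\leq3e^{-M_3}, \]
a contradiction.
\end{proof}

\begin{lemma}[Products of shifts are spread]\label{product}
There is a constant $C$ with the following property. Let $0\leq t<s$ and $q\leq M$, and let $f_1,\dots,f_q:V\to[0,e^M]$ be $(t+1,M^C)$-spread. Then for all but a proportion $e^{-M}$ of $(h_1,\dots,h_q)$, the function $(1+1/M)^{-1}\prod_lf_l(x+h_l)$ is $(t,M)$-spread.
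\end{lemma}

\begin{proof}
Let $K_l$ be the largest mean of the product of the first $l$ factors on a variety of degree at most $t$ and codimension at most $M$, so that $K_0=1$. Let $M'$ be a large constant multiple of $M^2$. Given $h_1,\dots,h_{l-1}$, apply Lemma \ref{shift} with parameter $M'$, with $f=e^{-M}f_l$, $\theta=e^{-M}$ and $g=e^{-M^2}\prod_{i<l}f_i(\cdot+h_i)$. After translating by $h_l$ and using \eqref{warning}, we get
\[ K_l\leq(1+1/M')K_{l-1}+1/M' \]
for all but a proportion $e^{-M'}$ of $h_l$. The lemma follows by induction on $l$.
\end{proof}

So far we have only upper bounds. The last lemma is an upper bound too, but it allows signs. Its proof works because a tensor power of an orthogonal matrix is orthogonal, so the signs cost nothing however often H\"older's inequality is applied.

\begin{lemma}[A Tsirelson-type inequality]\label{tsirelson}
For $2\leq r\leq p$ there is $C_r\geq1$ with the following property. Let $\ell_i(y)=\sum_{j\neq i}c_{ij}y_j$ for $1\leq i\leq r$ and $y\in V^r$, where all $c_{ij}\in\F_p^\times$. Let $I$ be a set of size at most $e^M$, and let $(O_{\sigma\tau})$ be a real orthogonal $I\times I$ matrix. Let $a_\sigma,b_\sigma$ $(\sigma\in I)$ and $f_3,\dots,f_r$ be $(r-2,M^{C_r})$-spread functions with values in $[0,e^M]$. Then
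\begin{equation}\label{ts}
\Big|\frac1{|I|}\sum_{\sigma,\tau\in I}O_{\sigma\tau}\,\E_y\,a_\sigma(\ell_1(y))\,b_\tau(\ell_2(y))\prod_{i=3}^rf_i(\ell_i(y))\Big|\leq1+\frac1M.
\end{equation}
\end{lemma}

\begin{proof}
When $r=2$ the left side is $|I|^{-1}|\sum O_{\sigma\tau}(\E a_\sigma)(\E b_\tau)|$. This is at most $1$, since all the means lie in $[0,1]$.

Let $r\geq3$. The expression to be bounded is $\E_{y_1,\dots,y_{r-1}}f_r(\ell_r)\,T$, where
\[ T:=\E_{y_r}\frac1{|I|}\sum_{\sigma,\tau}O_{\sigma\tau}\,a_\sigma(\ell_1)\,b_\tau(\ell_2)\prod_{i=3}^{r-1}f_i(\ell_i). \]
Put $q:=4\lceil M\rceil^2$. Since $\E f_r\leq1$ and $f_r\leq e^M$, H\"older's inequality bounds it by $e^{M/q}\|T\|_q$.

Expand $\E T^q$ using $q$ independent copies $z_1,\dots,z_q$ of $y_r$. For fixed $z$ we obtain an expression of the shape \eqref{ts} in the variables $y_1,\dots,y_{r-1}$. Its index set is $I^q$, its matrix is $O^{\otimes q}$, and its functions are
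\[ \prod_{l=1}^qa_{\sigma_l}(x+c_{1r}z_l),\qquad\prod_{l=1}^qb_{\tau_l}(x+c_{2r}z_l),\qquad\prod_{l=1}^qf_i(x+c_{ir}z_l). \]
Let $M'$ be a large constant multiple of $Mq$. Apply Lemma \ref{product}, with parameter $M'^{C_{r-1}}$, to each of these at most $2e^{Mq}+r$ functions; this is permitted if $C_r$ is large enough. Outside a set of $z$ of measure $e^{-M'/2}$, all of them are $(r-3,M'^{C_{r-1}})$-spread after division by $1+1/M'$. For such $z$ the inductive hypothesis bounds the expression by $(1+1/M')^r\leq2$. The other $z$ contribute at most $e^{-M'/2}e^{rMq}\leq1$. Hence $\|T\|_q\leq3^{1/q}$, and $e^{M/q}3^{1/q}\leq1+1/M$.
\end{proof}

\emph{Deduction of Proposition \ref{count}.} For $S\subseteq\F_p$ put $\Lambda_S:=\E_{x,h}\prod_{i\in S}f(x+ih)$. If $(y_j)_{j\in\F_p}$ are independent and uniform, then so are $x=-\sum_jjy_j$ and $h=\sum_jy_j$, and $x+ih=\sum_j(i-j)y_j$. So Lemma \ref{tsirelson} applies with $r=p$ to the points of a line, taken in any order.

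We show by induction on $|S|$ that $\Lambda_S=1+O(\eps_0^{2^{-|S|}})$. This is clear for $|S|\leq1$. Otherwise choose distinct $i,j\in S$. Apply the lemma with $I=\{0,1\}$, placing $(a_0,a_1)=(1,f)$ at the point $i$ and $(b_0,b_1)=(1,f)$ at the point $j$. Place $f$ at the other points of $S$, and $1$ elsewhere. Maximising over $O$, we find that the matrix
\[ \begin{pmatrix}\Lambda_{S\setminus\{i,j\}}&\Lambda_{S\setminus\{i\}}\\ \Lambda_{S\setminus\{j\}}&\Lambda_S\end{pmatrix} \]
has trace norm at most $2+2/M$. By induction three of its entries are $1+O(\eta)$, where $\eta:=\eps_0^{2^{1-|S|}}$. Writing $v:=\Lambda_S$, the matrix $\left(\begin{smallmatrix}1&1\\1&v\end{smallmatrix}\right)$ therefore has trace norm at most $2+O(\eta)$. The square of this norm is
\[ 3+v^2+2|v-1|\geq4+(v-1)^2, \]
so $v=1+O(\eta^{1/2})$. Taking $S=\F_p$ and $\eps_0$ small completes the proof. \qed

\section{Random subspaces of a uniform variety}\label{sec-sample}

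Let $1\leq j\leq s$, and let $\Phi:V\to\F_p^d$ have degree at most $j$. Call $\Phi$ \emph{$R$-uniform} if $\|e(\lambda\cdot\Phi)\|_{U^j}\leq e^{-R}$ for every $\lambda\neq0$. Put $Z:=\Phi^{-1}(0)$ and $U:=\F_p^m$. Let $\phi:U\to V$ be chosen uniformly from the affine maps with image in $Z$; it need not be injective. We show that $\phi$ is a faithful sample of $Z$, and in particular that it creates no new density increments.

\begin{proposition}\label{sample}
For each $M$ there are $m,R\leq M^{O(1)}$ such that the following hold whenever $d\leq M$ and $\Phi$ is $R$-uniform.
\begin{enumerate}
\item If $G:V\to[0,1]$, then $|\E_UG\circ\phi-\E_ZG|\leq e^{-M}$ with probability at least $1-e^{-M}$.
\item If moreover $G$ is supported on $Z$, then \[|\E_\phi\Lambda(G\circ\phi)-p^{(j+1)d}\Lambda(G)|\leq e^{-M}.\]
\item Let $F:V\to[-1,1]$ and $|\mathbf d'|\leq M$. Suppose that $\E_ZF1_Y\leq0$ for every variety $Y\subseteq V$ of type $\mathbf d'$. Then with probability at least $1-e^{-M}$ we have $\E_U(F\circ\phi)1_{Y'}\leq e^{-M}$ for every variety $Y'\subseteq U$ of type $\mathbf d'$.
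\end{enumerate}
\end{proposition}

We will take $m$ to be a large power of $M$, rounded up, and we set
\[ R:=\Big(m+M\binom{m+s}{s}\Big)\log p. \]
Write $\phi(u)=x_0+\sum_iu_ix_i$ and expand $\Phi(\phi(u))=\sum_{|a|\leq j}\Phi_a(x_0,\dots,x_m)u^a$. Since $j<p$, the image of $\phi$ lies in $Z$ if and only if every $\Phi_a$ vanishes. For $\lambda=(\lambda_a)$ with $\lambda_a\in\F_p^d$, put $\Psi_\lambda:=\sum_a\lambda_a\cdot\Phi_a$. This is a polynomial of degree at most $j$ on $V^{m+1}$. Let $J_k$ be the set of $\lambda$ supported on the multi-indices that involve only $u_1,\dots,u_k$. Then $|J_k|=p^{d\binom{k+j}{j}}$, and $\sum_{\lambda\in J_k}e(\Psi_\lambda)$ is $|J_k|$ times the indicator of the event $x_0+\Span(x_1,\dots,x_k)\subseteq Z$.

\begin{lemma}[Distribution of small subspaces]\label{marginal}
Let $0\leq k\leq s+1$, let $u,v_1,\dots,v_k\in U$ be uniformly random, and let $G:V^{k+1}\to\C$ be $1$-bounded. Then the expectation of $G$ at the tuple $(\phi(u),\phi(u+v_1)-\phi(u),\dots,\phi(u+v_k)-\phi(u))$ is
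\begin{equation}\label{marg}
\sum_{\lambda\in J_k}\E_{x_0,\dots,x_k\in V}\,G\,e(\Psi_\lambda)+O(p^{-m}).
\end{equation}
\end{lemma}

\begin{proof}
The degree $j$ part of $\lambda_a\cdot\Phi_a$ has multidegree $(j-|a|,a_1,\dots,a_m)$ in $(x_0,\dots,x_m)$. Differencing $\Psi_\lambda$ this many times in the respective variables leaves exactly $T_{\lambda_a\cdot\Phi}$. So \eqref{weyl} gives $|\E\,e(\Psi_\lambda)|\leq e^{-R}$ for $\lambda\neq0$. If $\lambda\notin J_k$, we may difference first in some $x_i$ with $i>k$, and we get $|\E\,G(x_0,\dots,x_k)e(\Psi_\lambda)|\leq e^{-R}$ as well. Now $|J_m|e^{-R}\leq p^{-m}$. It follows that maps $\phi$ with image in $Z$ exist, and that
\[ \E_\phi G(x_0,\dots,x_k)=\frac{\sum_{\lambda\in J_m}\E\,G\,e(\Psi_\lambda)}{\sum_{\lambda\in J_m}\E\,e(\Psi_\lambda)} \]
is given by \eqref{marg}. Finally, the law of $\phi$ is invariant under affine automorphisms of $U$, and $v_1,\dots,v_k$ are linearly independent with probability $1-O(p^{-m})$.
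\end{proof}

\begin{lemma}[Local phases come from global phases]\label{approx}
There are constants $c>0$ and $C_0$ with the following property. If $M\leq M'\leq m^c$ and $0\leq t\leq s$, then every $1$-bounded $G:V\to\C$ is within $e^{-M'}$, in the seminorm $N_t$, of a combination of weight at most $\exp(M'^{C_0})$ of phases of degree at most $t$.
\end{lemma}

\begin{proof}
We use downward induction on $t$. By taking $c$ small we ensure that $p^{-m}$ and $e^{-R}$ are negligible compared with every quantity $\exp(-M'^{O(1)})$ below.

Let $t=s$, and let $g$ be $1$-bounded. Apply Lemma \ref{marginal}, with $k=s+1$, to the product defining $\|g\circ\phi\|_{U^{s+1}}^{2^{s+1}}$. Each monomial of $\Psi_\lambda$ omits one of $x_1,\dots,x_{s+1}$, and so does each factor of this product other than $g(x_0+\dots+x_{s+1})$. The usual box norm inequality therefore gives
\[ N_s(g)^{2^{s+1}}\leq\E_\phi\|g\circ\phi\|_{U^{s+1}}^{2^{s+1}}\leq p^{O(d)}\|g\|_{U^{s+1}}+O(p^{-m}). \]
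Let $S$ be the set of points that $\phi(u)$ takes with probability more than $2p^d/|V|$. Lemma \ref{marginal} with $k=0$ and $G=1_S$ shows that $\phi(u)\in S$ with probability $O(p^{-m})$. So the seminorm $N(g):=N_s(g1_{V\setminus S})$ satisfies
\[ N(g)\leq2p^d\|g\|_1,\qquad |N(g)-N_s(g)|\ll p^{-m}\|g\|_\infty. \]
Lemma \ref{duality}, applied to $N$ with parameters $O(M')$, gives the case $t=s$.

Now suppose that the lemma holds for some $t\geq1$. Since $N_{t-1}\leq N_t$, we may approximate $G$ to within $\frac12e^{-M'}$ in $N_{t-1}$ by a combination, of weight $K=\exp(M'^{O(1)})$, of phases $e(Q)$ with $\deg Q\leq t$. Drop those with $N_{t-1}(e(Q))\leq e^{-M'}/2K$. For each of the others, $\E_\phi\|e(Q\circ\phi)\|_{U^t}^{2^t}\geq\exp(-M'^{O(1)})$. By Lemma \ref{marginal} there is then $\lambda\in J_t$ with
\[ |\E\,e(T_Q(x_1,\dots,x_t)+\Psi_\lambda)|\geq\exp(-M'^{O(1)}). \]
If $t<j$ then $\lambda=0$. Indeed, otherwise the $j$-fold differencing in the proof of Lemma \ref{marginal} would remove $T_Q$ and bound this average by $e^{-R}$. In every case we now difference once in each of $x_1,\dots,x_t$. By \eqref{weyl},
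\[ \|e(Q+\lambda'\cdot\Phi)\|_{U^t}\geq\exp(-M'^{O(1)}), \]
where $\lambda':=\lambda_{(1,\dots,1,0,\dots,0)}$ if $t=j$, and $\lambda':=0$ otherwise. By Theorem \ref{rank}, $e(Q)$ agrees on $Z$ with a combination of weight $\exp(M'^{O(1)})$ of phases of degree at most $t-1$. Since $N_{t-1}$ depends only on values on $Z$, this completes the induction.
\end{proof}

\emph{Deduction of Proposition \ref{sample}.} Let $C_1\geq1$ be given by Proposition \ref{global} for the constant $C_0$ of Lemma \ref{approx}. Put $M_1:=M^{C_1}$, and choose $m$ with $m^c\geq3M_1$. Part (2) is Lemma \ref{marginal} with $k=1$.

For $1$-bounded $G$, Lemma \ref{approx} with $t=0$ says that $\E_UG\circ\phi$ is within $e^{-3M_1}$ of a constant on average. By Lemma \ref{marginal} with $k=0$, its expectation is $\E_ZG+O(p^{-m})$. Hence
\begin{equation}\label{conc}
\E_\phi|\E_UG\circ\phi-\E_ZG|\leq3e^{-3M_1}<e^{-2M_1},
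\end{equation}
and (1) follows from Markov's inequality.

Suppose that (3) fails. Apply Proposition \ref{global} with $\tau=s$ and $M_0=M$, taking $\cQ_t$ to be the space of all polynomials of degree at most $t$. Hypothesis (a) is Lemma \ref{approx}. The resulting $\cQ$-set $Y$ is a variety of type $\mathbf d'$, whatever its size, and $\E_U(F1_Y)\circ\phi\geq e^{-M_1}$ with probability at least $e^{-M_1}$. Since $\E_ZF1_Y\leq0$, this contradicts \eqref{conc}. \qed

\section{Proof of the main theorem}\label{sec-main}

Fix a sufficiently large constant $C_2$. Let $L\geq L_0$, where $L_0$ is a sufficiently large constant, and define
\[ D_{s+1}:=L^{C_2},\qquad D_j:=D_{j+1}^{C_2},\qquad w_j:=D_{j+1}^{-2}\qquad(1\leq j\leq s). \]
Put $\cost_L(\mathbf d):=\sum_jw_jd_j$, so that equations of low degree are much cheaper than equations of high degree. For $f:V\to[0,1]$, not identically zero, define the \emph{complexity}
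\[ \comp_L(f):=\min_{W,\mathbf d}\big(\log(1/\E_Wf)+\cost_L(\mathbf d)\big), \]
where $W$ runs over the varieties of type $\mathbf d$. It is nonincreasing in $L$. The theorem will follow by iterating the next result.

\begin{proposition}[Lines in the optimal variety]\label{structure}
Suppose that $\comp_L(f)\leq L$. Let $W,\mathbf d$ attain the minimum, and put $\delta:=\E_Wf$. Then
\[ \Lambda(f1_W)\gg\delta^p\Lambda(1_W)\qquad\text{and}\qquad\Lambda(f1_W)\geq\exp(-L^{O(1)}). \]
\end{proposition}

\begin{proof}
We drop the subscript $L$. By hypothesis $\delta e^{-\cost(\mathbf d)}\geq e^{-L}$, and so $d_j\leq L/w_j\leq D_{j+1}^3$. For $1\leq j\leq s+1$ put
\[ \mathbf d^{(j)}:=(0,\dots,0,d_j,\dots,d_s),\qquad\kappa_j:=p^{-\sum_{i\geq j}(i+1)d_i}. \]
Let $\eta_j:=w_j/10$ for $j\leq s$, and $\eta_{s+1}:=\eps_0/10$. Keeping $\delta$ and $\mathbf d$ fixed, we prove the following claim by downward induction on $j$.

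\smallskip
\emph{Claim.} Let $V$ be any space, $f:V\to[0,1]$ any function, and $W\subseteq V$ a variety of type $\mathbf d^{(j)}$. Suppose that
\begin{enumerate}
\item[(i)] $\E_Wf\geq\delta e^{-\eta_j}$;
\item[(ii)] $\E_Yf\leq\delta\exp\big(\eta_j+\cost(\mathbf d')-\cost(\mathbf d^{(j)})\big)$ for every variety $Y$ of any type $\mathbf d'$ with $|\mathbf d'|\leq D_j$.
\end{enumerate}
Then $\Lambda(f1_W)\gg\delta^p\kappa_j$ and $\Lambda(1_W)\ll\kappa_j$.
\smallskip

By minimality, the original $f$ and $W$ satisfy (i) and (ii) with $j=1$. So the claim implies the proposition.

If $j=s+1$ then $W=V$, and every $\mathbf d'$ in (ii) has cost at most $w_sD_{s+1}\leq\eta_{s+1}$. Thus $\delta^{-1}e^{-2\eta_{s+1}}f$ is $(s,L^{C_2})$-spread, is bounded by $e^L$, and has mean at least $1-\eps_0$. The claim follows from Proposition \ref{count}.

Let $j\leq s$. Write $W=Z\cap W'$, where $Z=\Phi_j^{-1}(0)$ and $W'$ has type $\mathbf d^{(j+1)}$. Put $D:=D_{j+1}$ and $M:=D^4$, and take $m,R$ from Proposition \ref{sample}. Note that $|\mathbf d^{(j)}|\leq sD^3$.

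We first show that $\Phi_j$ is $R$-uniform. If not, Theorem \ref{rank} shows that some $\lambda\cdot\Phi_j$ with $\lambda\neq0$ is a function of $D^{O(1)}$ polynomials of degree at most $j-1$ (and is constant if $j=1$). Fixing their values partitions $W$ into varieties with one fewer equation of degree $j$, and with $D^{O(1)}$ new equations of degree $j-1$ (none if $j=1$). If $C_2$ is large, their type $\mathbf d'$ satisfies $|\mathbf d'|\leq D_j$ and
\[ \cost(\mathbf d')-\cost(\mathbf d^{(j)})\leq-w_j+D_j^{-1}\leq-w_j/2. \]
On one of them $f$ has mean at least $\delta e^{-\eta_j}$. This contradicts (ii).

Now let $\phi$ be the random map into $Z$ of Proposition \ref{sample}. We show that, with probability at least $1-e^{-M/2}$, the function $f\circ\phi$ and the set $\phi^{-1}(W')$ satisfy the hypotheses of the claim for $j+1$. We use the inequality $\eta_{j+1}-\eta_j\geq D^{-2}$.

By \eqref{warning} and (i), both $\E_Z1_{W'}$ and $\E_Zf1_{W'}$ are at least $\exp(-O(D^3))$. So part (1) of Proposition \ref{sample} shows that, with probability at least $1-2e^{-M}$, the set $\phi^{-1}(W')$ is a variety of type $\mathbf d^{(j+1)}$ for which (i) holds.

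For (ii), fix one of the $D^{O(1)}$ types $\mathbf d'$ with $|\mathbf d'|\leq D$, and put
\[ \theta:=\delta\exp\big(\eta_j+\cost(\mathbf d')-\cost(\mathbf d^{(j+1)})\big)\geq e^{-L}. \]
We may assume that $\theta\leq1$. If $Y\subseteq V$ has type $\mathbf d'$, then $Y\cap Z$ is either empty or a variety of cost $\cost(\mathbf d')+w_jd_j$ and codimension at most $D_j$. Hence (ii) gives $\E_Z(f-\theta)1_Y\leq0$. By part (3) and \eqref{warning}, with probability at least $1-e^{-M}$ the mean of $f\circ\phi$ on every variety of type $\mathbf d'$ is at most
\[ \theta+e^{-M}p^{sD}\leq\theta e^{\eta_{j+1}-\eta_j}. \]
A union bound over $\mathbf d'$ gives (ii) for $j+1$.

Finally, apply part (2) to $f1_W$ and to $1_W$, and use the claim for $j+1$. The errors are $O(e^{-M/2})$, which is negligible compared with $\delta^p\kappa_{j+1}\geq\exp(-O(D^3))$. We obtain
\[ p^{(j+1)d_j}\Lambda(f1_W)\gg\delta^p\kappa_{j+1},\qquad p^{(j+1)d_j}\Lambda(1_W)\ll\kappa_{j+1}, \]
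which is the claim for $j$.
\end{proof}

\emph{Deduction of Theorem \ref{main}.} For $h\in V$ put $f_h(x):=\prod_{i\in\F_p}f(x+ih)$. Suppose that $\comp_L(f)\leq L$, and let $W,\mathbf d,\delta$ be as in Proposition \ref{structure}. The set $W_h:=\bigcap_i(W-ih)$ is either empty or a variety of type $p\mathbf d$. For a small constant $c>0$, the proposition gives
\[ \E_h\E_x(f_h(x)-c\delta^p)1_{W_h}(x)=\Lambda(f1_W)-c\delta^p\Lambda(1_W)\geq\exp(-L^{O(1)}). \]
The inner average is at most $1$, so it is positive for a proportion $\exp(-L^{O(1)})$ of $h$. For each such $h$ the function $f_h$ has mean at least $c\delta^p$ on $W_h$, and hence
\[ \comp_L(f_h)\leq p\comp_L(f)+\log(1/c). \]

Start with $f=1_A$ and $L^{(0)}:=\max(L_0,\log(1/\alpha))$. Taking $W=V$ shows that $\comp_{L^{(0)}}(f)\leq L^{(0)}$. Put $L^{(i+1)}:=pL^{(i)}+\log(1/c)$, so that $L^{(i)}\ll p^i\log(2/\alpha)$. Apply the preceding step $m$ times. For a proportion at least
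\[ \exp\Big(-\sum_{i<m}(L^{(i)})^{O(1)}\Big) \]
of the tuples $(h_1,\dots,h_m)$, the indicator $g$ of the set
\[ \{x:x+\Span(h_1,\dots,h_m)\subseteq A\} \]
satisfies $\comp_{L^{(m)}}(g)\leq L^{(m)}$. By \eqref{warning}, this set then has density at least $\exp(-(L^{(m)})^{O(1)})$. This proves the first assertion of the theorem. The tuples in which $h_1,\dots,h_m$ are linearly dependent have proportion at most $p^{m-n}$, so the second assertion follows on increasing $C$. \qed

\emph{Remark.} The argument loses a polynomial factor at several points, so it does not decide whether every dense set contains a subspace of dimension $(1-o(1))\log_pn$, as a random set does. Nor do we prove the integer analogue: that for each $k$, dense subsets of $[N]$ contain proper generalised progressions with sides of length $k$ and dimension $c_k\log\log N$. Our proof of Proposition \ref{sample}(3) uses the fact that a polynomial in many polynomials is again a single polynomial, and this has no direct counterpart for nilsequences.

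\begin{thebibliography}{99}

\bibitem{afklm} A.~Abboud, N.~Fischer, Z.~Kelley, S.~Lovett and R.~Meka, \emph{New graph decompositions and combinatorial Boolean matrix multiplication algorithms}, Proc. STOC 2024.

\bibitem{bloom-sisask} T.~F.~Bloom and O.~Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essent. Number Theory \textbf{2} (2023), 15--44.

\bibitem{bonin-qin} J.~E.~Bonin and H.~Qin, \emph{Size functions of subgeometry-closed classes of representable combinatorial geometries}, Discrete Math. \textbf{224} (2000), 37--60.

\bibitem{clp} E.~Croot, V.~F.~Lev and P.~P.~Pach, \emph{Progression-free sets in $\mathbb Z_4^n$ are exponentially small}, Ann. of Math. \textbf{185} (2017), 331--337.

\bibitem{eg} J.~S.~Ellenberg and D.~Gijswijt, \emph{On large subsets of $\F_q^n$ with no three-term arithmetic progression}, Ann. of Math. \textbf{185} (2017), 339--343.

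\bibitem{fhhk} Y.~Filmus, H.~Hatami, K.~Hosseini and E.~Kelman, \emph{Sparse graph counting and Kelley--Meka bounds for binary systems}, Proc. FOCS 2024.

\bibitem{fox-pham} J.~Fox and H.~T.~Pham, \emph{Popular progression differences in vector spaces II}, Discrete Anal. (2019).

\bibitem{fy} B.~Frederickson and L.~Yepremyan, \emph{Vector space Ramsey numbers and weakly Sidorenko affine configurations}, preprint (2023).

\bibitem{fk} H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for IP-systems and combinatorial theory}, J. Analyse Math. \textbf{45} (1985), 117--168.

\bibitem{gijswijt} D.~Gijswijt, \emph{Excluding affine configurations over a finite field}, Discrete Anal. (2023).

\bibitem{gowers-longaps} W.~T.~Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{gowers-hb} W.~T.~Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010), 573--606.

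\bibitem{green-tao-yet} B.~Green and T.~Tao, \emph{Yet another proof of Szemer\'edi's theorem}, in An Irregular Mind, Bolyai Soc. Math. Stud. \textbf{21} (2010), 335--342.

\bibitem{janzer} O.~Janzer, \emph{Polynomial bound for the partition rank vs the analytic rank of tensors}, Discrete Anal. (2020).

\bibitem{km} Z.~Kelley and R.~Meka, \emph{Strong bounds for 3-progressions}, Proc. FOCS 2023, 933--973; arXiv:2302.05537.

\bibitem{lss} J.~Leng, A.~Sah and M.~Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.

\bibitem{milicevic-rank} L.~Mili\'cevi\'c, \emph{Polynomial bound for partition rank in terms of analytic rank}, Geom. Funct. Anal. \textbf{29} (2019), 1503--1530.

\bibitem{milicevic-inverse} L.~Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $\mathsf U^k(\F_p^n)$ norm in the high characteristic}, arXiv:2609.33733.

\bibitem{openai} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint (September 2026), \texttt{github.com/openai/math}.

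\bibitem{szemeredi-4} E.~Szemer\'edi, \emph{On sets of integers containing no four elements in arithmetic progression}, Acta Math. Acad. Sci. Hungar. \textbf{20} (1969), 89--104.

\bibitem{tsirelson} B.~S.~Tsirelson, \emph{Quantum generalizations of Bell's inequality}, Lett. Math. Phys. \textbf{4} (1980), 93--100.

\bibitem{warning} E.~Warning, \emph{Bemerkung zur vorstehenden Arbeit von Herrn Chevalley}, Abh. Math. Sem. Univ. Hamburg \textbf{11} (1935), 76--83.

\end{thebibliography}

\end{document}
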